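\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\Kin}{\mathsf{K}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SL}{SL}
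\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Curv}{Curv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{lin}

\begin{document}

\title{Local kinematic formulae in isotropic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a Riemannian isotropic space, the mean value of an invariant curvature measure of the intersection of a fixed and a moving set is bilinear in the invariant curvature measures of the two sets. We determine this bilinear expression in closed form for every isotropic space. In particular, we obtain the local kinematic formulae in the quaternionic space forms of all dimensions and in the octonionic planes. The coefficients are products of Gamma functions or, for the Gauss curvature measure, values of the digamma function. They result from a direct evaluation of the kinematic integral for polytopes, in which the algebra of valuations plays no role.
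\end{abstract}

\maketitle

\section{Introduction}

Federer's \emph{local kinematic formula} \cite{Fed} describes the mean curvature measures of the intersection of two bodies, one of which is placed at random. For convex bodies $K,K'\subset\R^n$, Borel sets $\beta,\beta'$ and $0\le j\le n$, it reads
\begin{equation}\label{Federer}
\int\phi_j(K\cap gK',\beta\cap g\beta')\,\mu(\dd g)
=\sum_{k=j}^n\frac{\Gamma(\frac{k+1}2)\Gamma(\frac{n-k+j+1}2)}{\Gamma(\frac{j+1}2)\Gamma(\frac{n+1}2)}\,\phi_k(K,\beta)\,\phi_{n-k+j}(K',\beta').
\end{equation}
Here $\phi_0,\dots,\phi_n$ are the curvature measures which localize the intrinsic volumes, and $\mu$ is the Haar measure of the motion group. The classical theory is presented in \cite[Chap.~4.4]{Schn}.

The natural setting for such formulae is an \emph{isotropic space}, that is, a Riemannian manifold with a group of isometries acting transitively on the unit tangent bundle. The invariant curvature measures of such a space form a vector space of finite dimension, and Fu \cite{Fu} showed that they satisfy a closed system of formulae of type \eqref{Federer}. By the transfer principle of Howard \cite{How} (see also \cite{BFS}), the constants in this system depend only on the isotropy group. If connected, this group is one of
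\[
\SO(n),\ \U(d),\ \SU(d),\ \Sp(d),\ \Sp(d)\U(1),\ \Sp(d)\Sp(1),\ \mathrm G_2,\ \Spin(7),\ \Spin(9).
\]
The quaternionic projective and hyperbolic spaces belong to $\Sp(d)\Sp(1)$, and the octonionic planes belong to $\Spin(9)$. Finding the constants is a basic problem of integral geometry.

Most of the progress on this problem concerns the \emph{global} formulae, which involve only total measures and can be studied by means of Alesker's product of valuations. In flat spaces, they were found by Bernig \& Fu \cite{BF11} for $\U(d)$, by Bernig \cite{B09,B11} for $\SU(d)$, $\mathrm G_2$ and $\Spin(7)$, by Bernig \& Solanes \cite{BS} for $\Sp(2)\Sp(1)$, and by Kotrbat\'y \& Wannerer \cite{KW} for $\Spin(9)$.

The local formulae contain more information, since a nonzero invariant curvature measure may have total mass zero on every body. Bernig, Fu \& Solanes \cite{BFS} determined them for $\U(d)$ and described the associated algebra of \emph{dual curvature measures} in \cite{BFS2}. Solanes \& Wannerer \cite{SW} determined them for $\SU(3)$ and $\mathrm G_2$. In these works, the local formulae are extracted from the global formulae in flat and in curved spaces. The paper \cite{BS} was intended as a first step towards the quaternionic space forms. To our knowledge, however, the local formulae have remained unknown for $\Sp(d)\Sp(1)$ for every $d\ge2$, and also for $\Spin(9)$.

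In the present work, we determine the local kinematic formulae of all isotropic spaces at once. The invariant curvature measures are collected into vector-valued measures, whose values are equivariant maps on the unit sphere. The kinematic formula multiplies the spherical harmonic components of these maps, with explicit coefficients which do not depend on the group. For the quaternionic groups, we reduce this product, in every dimension, to a formula in a free algebra with eighteen generators.

Our starting point is the method by which Hug \& Weis \cite{HW} obtained kinematic formulae for tensorial curvature measures under $\SO(n)$. They evaluate the kinematic integral for polytopes face by face. The normal cone of an intersection is a sum of two normal cones, and a Gaussian weight turns the spherical integral over this sum into an integral over the product of the cones. The Jacobian of this substitution and the translative integral together produce the \emph{square} of a subspace determinant. In \cite{HW}, the resulting expression is averaged over Grassmannians, which requires the full rotation group. We observe that the squared determinant is exactly the factor which appears when two double forms are multiplied. After it has been absorbed in this way, the two polytopes can be averaged separately, and transitivity on the sphere suffices.

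Several further ingredients have precedents. Exterior products of forms describe the convolution of valuations \cite{BF06} and the local \emph{additive} kinematic formulae \cite{B19}. Faifman \& Wannerer \cite{FW} identified Alesker's Fourier transform of valuations with the Fourier transform of homogeneous forms, and Theorem~\ref{ThmAlg} below is a local counterpart of this point of view. The multipliers which we use occur in the kinematic formulae for area measures of Goodey, Hug \& Weil \cite{GHW}. Squared subspace determinants are separated by different means in \cite{HRW}. The invariant theory of $\Sp(d)$ was used by Bernig \cite{B12} to count invariant valuations.

Section~\ref{secPre} fixes the notation and describes the invariant curvature measures. Section~\ref{secMain} contains the general formula (Theorem~\ref{ThmMain}) and its quaternionic and octonionic forms. The required facts on group averages, Gaussian integrals and invariants are collected in Section~\ref{secAux}, and Theorem~\ref{ThmMain} is proved in Section~\ref{secProof}. An example is worked out in an appendix.

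\section{Preliminaries}\label{secPre}

Let $n\ge2$, and let $e_1,\dots,e_n$ be the standard basis of $\R^n$. We write $\cH^j$ for the Hausdorff measure, $\omega_n=2\pi^{n/2}/\Gamma(\frac n2)$ for the area of $\Sn$, and $\sigma$ for the invariant probability measure on $\Sn$. Throughout, $G\subset\SO(n)$ is a compact group acting transitively on $\Sn$, with Haar probability measure $\nu$. A subscript $\C$ denotes complexification, and scalar products are extended bilinearly.

For a polytope $P$, let $\cF_j(P)$ be the set of its $j$-faces. The normal cone at a face $F$ is denoted by $N(P,F)$ and its linear hull by $F^\perp$. For linear subspaces $L,L'$, let $[L,L']$ be the volume of the parallelepiped spanned by an orthonormal basis of $L$ together with one of $L'$. It is zero if $L\cap L'\ne\{0\}$, and otherwise it is the Jacobian of the addition map $L\times L'\to L+L'$.

Let $\Lambda$ be the exterior algebra of $\R^n\oplus\R^n$ with its induced scalar product, and let $\theta_1(x),\theta_2(x)\in\Lambda^1$ be the two copies of $x\in\R^n$. The group $G$ acts on both copies, and $\SL(2)$ acts by linear substitutions of the pair $(\theta_1,\theta_2)$. We put
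\[
q(x):=\theta_1(x)\theta_2(x),\qquad Q:=\sum_{i=1}^nq(e_i),\qquad \Pi(L):=q(b_1)\cdots q(b_p),
\]
where $b_1,\dots,b_p$ is any orthonormal basis of the subspace $L$. These elements are central, and $q(x)^2=0$. Since each of the two copies contributes one determinant, we have
\begin{equation}\label{key}
\Pi(L)\,\Pi(L')=[L,L']^2\,\Pi(L+L').
\end{equation}
Let $\D^p$ be the span of all $\Pi(L)$ with $\dim L=p$. We call its elements \emph{double forms}. By the skew Cauchy formula, the $\SL(2)$-invariants in $\Lambda^{2p}$ form an irreducible $\mathrm{GL}(n)$-module, so they coincide with $\D^p$. For $u\in\Sn$ and $p\ge1$, it follows that
\begin{equation}\label{div}
\{a\in\D^p:\theta_1(u)a=0\}=q(u)\D^{p-1}=\lin\{\Pi(L):u\in L,\ \dim L=p\}.
\end{equation}
In fact, an $\SL(2)$-invariant $a$ which is annihilated by $\theta_1(u)$ is also annihilated by $\theta_2(u)$. Hence $a=q(u)a'$ with a unique $a'$ in the exterior algebra of $u^\perp\oplus u^\perp$, and $a'$ is again $\SL(2)$-invariant.

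Let $\cE^p$ be the space of $G$-equivariant maps $\Sn\to\D^p$, with the pointwise product $\cE^p\times\cE^r\to\cE^{p+r}$ and the scalar product $(a,b):=\int\langle a,b\rangle\,\dd\sigma$. Such a map is smooth and determined by its value at $e_1$. Thus $\cE^p$ has finite dimension, and it is stable under the spherical Laplacian. Every $a\in\cE^p$ is therefore a finite sum
\[
a=\sum_{m\ge0}a_m,\qquad a_m\in\cE^p,
\]
where $a_m$ is a vector-valued spherical harmonic of degree $m$. We define
\[
\cA^0:=\R,\qquad\cA^p:=q\,\cE^{p-1}\quad(1\le p\le n),\qquad\cA:=\cA^0\oplus\dots\oplus\cA^n.
\]
By \eqref{div} and the uniqueness of $a'$, the space $\cA^p$ consists of those $a\in\cE^p$ with $\theta_1(u)a(u)=0$ for all $u$. The space $\cA^n=\cE^n$ is spanned by the constant $\Pi(\R^n)=Q^n/n!$.

Now let $M$ be a connected oriented Riemannian manifold of dimension $n$. Let $\overline G$ be a closed group of orientation preserving isometries which is transitive on the unit tangent bundle and has isotropy group $G$ at $o\in M$. Its Haar measure is normalized by $\mu\{g:go\in\beta\}=\vol(\beta)$. The \emph{flat model} is $\R^n$ with the group $G\ltimes\R^n$ and $\mu=\nu\otimes\cH^n$. A smooth \emph{curvature measure} $\Phi(K,\beta)$ is the integral of a smooth $(n-1)$-form over the part of the normal cycle of $K$ above $\beta$, plus the integral of a smooth $n$-form over $K\cap\beta$. We use the following known facts.
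\begin{enumerate}
\item[(F1)] There is a linear map $\Kin$ from the space of invariant curvature measures to its tensor square such that
\[
\int_{\overline G}\Phi(K\cap gK',\beta\cap g\beta')\,\mu(\dd g)=\Kin(\Phi)(K,\beta;K',\beta')
\]
for all compact submanifolds with corners $K,K'$ and all Borel sets $\beta,\beta'$ (see \cite{Fu} and \cite[Sect.~2.3]{BFS}). By \cite{FPR}, this remains true for compact WDC sets, and thus for compact sets with positive reach.
\item[(F2)] The Levi-Civita connection identifies the invariant curvature measures of $M$ with the space $\Curv^G$ of invariant curvature measures of the flat model, and this identification commutes with $\Kin$ (see \cite[Theorem~2.23]{BFS}).
\item[(F3)] The elements of $\Curv^G$ are represented by invariant forms and are determined by their values on polytopes (see \cite[Sects.~2.2, 2.3]{BFS}).
\end{enumerate}

We parametrize $\Curv^G$ by $\cA$. For $w\in\cA^0$, let $\Phi_w(K,\beta):=w\vol(K\cap\beta)$. For $p\ge1$, $w\in\cE^p$ and a polytope $P$, let
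\begin{equation}\label{Phiw}
\Phi_w(P,\beta):=\sum_{F\in\cF_{n-p}(P)}\cH^{n-p}(F\cap\beta)\int_{N(P,F)\cap\Sn}\langle w(u),\Pi(F^\perp)\rangle\,\cH^{p-1}(\dd u).
\end{equation}
An invariant form $\varpi$ of bidegree $(n-p,p-1)$ on $\R^n\times\Sn$ gives an expression of the same shape, with integrand $\pm\varpi_u(b_{p+1},\dots,b_n;b_2,\dots,b_p)$. Here $b_1=u,b_2,\dots,b_n$ is a positive orthonormal basis whose first $p$ vectors span $F^\perp$, and the sign depends only on $n$ and $p$. The two groups of arguments arise from $\xi=b_1\wedge\dots\wedge b_p$ by the Hodge star and by contraction with $u$. Both operations are injective on $p$-vectors divisible by $u$. The integrands which occur are therefore exactly the invariant functions of $(u,\xi)$ which are quadratic in $\xi$, that is, linear in $\Pi(F^\perp)$. By \eqref{div}, each of them equals $\langle w(u),\Pi(F^\perp)\rangle$ for a unique $w\in\cA^p$. This integrand can be recovered from \eqref{Phiw} by taking an $n$-simplex with a narrow normal cone at $F$, and for $\beta$ the relative interior of $F$.

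Thus $w\mapsto\Phi_w$ is an isomorphism $\cA\to\Curv^G$, and the elements of $\Curv^G$ are determined by their values on $n$-simplices. By (F2), $\Phi_w$ is also defined in $M$. If $K\subset M$ is a smooth domain with outer normal $u$, principal curvatures $\kappa_i$ and principal directions $b_i$, then
\begin{equation}\label{smooth}
\Phi_w(K,\beta)=\frac1{(p-1)!}\int_{\partial K\cap\beta}\langle w(u),q(u)\,\II^{p-1}\rangle\,\dd\cH^{n-1},\qquad\II:=\sum_i\kappa_i\,q(b_i),
\end{equation}
where the tangent spaces are identified with $\R^n$ by elements of $\overline G$.

Finally, with an orthonormal basis $(w_i)$ of $\cA^p$, we define the $\cA^p$-valued curvature measure
\[
\bPhi^p:=\sum_i\Phi_{w_i}\,w_i.
\]
Its coordinates with respect to any basis of $\cA^p$ form a basis of the invariant curvature measures of degree $n-p$. We have
\begin{equation}\label{coord}
\Phi_w=(w,\bPhi^p)\qquad\text{for all }w\in\cE^p,
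\end{equation}
because neither side changes if each $w(u)$ is projected orthogonally to the space \eqref{div}. Note that $\bPhi^0=\vol$ and $\bPhi^n=\omega_n\phi_0\,\Pi(\R^n)$ in the flat model.

\section{The main results}\label{secMain}

Our main theorem gives the kinematic formula for $\bPhi^k$, and hence for all invariant curvature measures. We write $\psi=\Gamma'/\Gamma$.

\begin{Theorem}\label{ThmMain}
Let $(M,\overline G)$ be an isotropic space as above. For compact submanifolds with corners $K,K'\subset M$, Borel sets $\beta,\beta'\subset M$ and $0\le k\le n$,
\begin{equation}\label{main}
\int_{\overline G}\bPhi^k(K\cap gK',\beta\cap g\beta')\,\mu(\dd g)=\sum_{p+r=k}\bPhi^p(K,\beta)\star\bPhi^r(K',\beta').
\end{equation}
Here $\star$ is multiplication by a scalar if $p=0$ or $r=0$. For $a\in\cA^p$ and $b\in\cA^r$ with $p,r\ge1$, it is given by
\[
a\star b=\sum_{l,l',m}c_{n,p,r}^{l,l',m}\,(a_lb_{l'})_m\quad\text{if }k<n,\qquad\quad
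a\star b=\sum_lc_{p,r}^l\,a_lb_l\quad\text{if }k=n,
\]
where $l+l'-m$ is even in the first sum, and
\begin{align*}
c_{n,p,r}^{l,l',m}&:=(-1)^{\frac{l+l'-m}2}\,\frac{\Gamma(\frac n2)}2\,
\frac{\Gamma(\frac{p+l}2)}{\Gamma(\frac{n-p+l}2)}\,
\frac{\Gamma(\frac{r+l'}2)}{\Gamma(\frac{n-r+l'}2)}\,
\frac{\Gamma(\frac{n-k+m}2)}{\Gamma(\frac{k+m}2)},\\
c_{p,r}^l&:=\frac{(-1)^{l+1}}2\Big(\psi\big(\tfrac{p+l}2\big)+\psi\big(\tfrac{r+l}2\big)\Big).
\end{align*}
\end{Theorem}

Some comments are in order. All sums are finite, and the group enters only through the spaces $\cA^p$. For an orthonormal basis $(w_i)$ of $\cA$ consisting of homogeneous elements, the theorem states that
\[
\Kin(\Phi_w)=\sum_{i,j}(w,w_i\star w_j)\,\Phi_{w_i}\otimes\Phi_{w_j}.
\]
In other words, $(\cA,\star)$ is the algebra of dual curvature measures. By (F1), the formula extends to compact WDC sets. If $-\mathrm{id}\in G$, then only even $l$ occur. In this case the numbers $c^l_{p,r}$ may be replaced by the rational numbers $c_{p,r}^l-c_{p,r}^0$, since $\sum_l(-1)^la_lb_l=0$ for $k=n$ (see Section~\ref{sub4}).

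The coefficients factorize. For $0<s<n$, we define an invertible operator on finite sums of spherical harmonics by
\begin{equation}\label{Fs}
\F_sa:=\sum_m\ii^{-m}\,\frac{\Gamma(\frac n2)\,\Gamma(\frac{s+m}2)}{2\,\Gamma(\frac{n-s+m}2)}\,a_m.
\end{equation}
For $p,r\ge1$, the product in Theorem~\ref{ThmMain} can then be written as
\begin{equation}\label{star}
a\star b=\begin{cases}\F_k^{-1}(\F_pa\cdot\F_rb),&k<n,\\[1ex]
-4\,\Gamma(\tfrac n2)^{-2}\;\F_pa\cdot\frac{\partial}{\partial s}\F_sb\,\big|_{s=r},&k=n.\end{cases}
\end{equation}
For instance, if $G=\SO(n)$ and $1\le p<n$, then $\bPhi^p=\omega_p\frac{(n-p)!}{(n-1)!}\,\phi_{n-p}\,qQ^{p-1}$. From Lemma~\ref{LemFourier} we get
\[
\F_p\bPhi^p=\frac{\Gamma(\frac{n-p+1}2)}{\Gamma(\frac{n+1}2)}\,\phi_{n-p}\Big(\frac{\sqrt\pi}2(Q-q)\Big)^p,
\]
so that \eqref{star} returns the constants in \eqref{Federer} for $j\ge1$.

The transformed algebra has an intrinsic description. Put $\delta:=\sum_i\theta_1(e_i)\,\partial/\partial x_i$. Let $\cZ^p$ be the space of all $\tau\in\cE^p_\C$ for which the function $|x|^{-p}\tau(x/|x|)$ is annihilated by $\delta$ on $\R^n\setminus\{0\}$.

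\begin{Theorem}\label{ThmAlg}
For $1\le p\le n-1$, the operator $\F_p$ maps $\cA^p_\C$ isomorphically onto $\cZ^p$. Hence, modulo its one-dimensional part of degree $n$, the complexified algebra of dual curvature measures is isomorphic to $\C\oplus\cZ^1\oplus\dots\oplus\cZ^{n-1}$ with the pointwise exterior product, truncated in degree $n$.
\end{Theorem}

\begin{proof}
Let $a\in\cE^p_\C$ and $T(x):=|x|^{p-n}a(x/|x|)$. We have $a\in\cA^p_\C$ if and only if $\theta_1(x)T(x)=0$, that is, if and only if the distribution $\delta\widehat T$ vanishes. By Lemma~\ref{LemFourier}, $\widehat T$ is a nonzero multiple of $|x|^{-p}(\F_pa)(x/|x|)$. It remains to show that $\delta\widehat T=0$ if $\delta\widehat T$ is supported at the origin. In this case $\theta_1(x)T(x)$ is a polynomial which is homogeneous of degree $p+1-n$. So it vanishes for $p<n-1$. For $p=n-1$, it is a $G$-invariant constant in $\bigwedge^n\C^n\otimes\bigwedge^{n-1}\C^n\cong\C^n$, and hence zero as well. The last assertion follows from \eqref{star}.
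\end{proof}

In suitable coordinates, all constants become $0$ or $\pm1$. For increasing sequences $I=(i_t)$ and $J=(j_t)$ of the same length $p<n$ in $\{1,\dots,n\}$, let $\Psi_{I,J}$ be the coefficient of $\prod_t\theta_1(e_{i_t})\theta_2(e_{j_t})$ in $(\F_p\bPhi^p)(e_1)$, and let $\Psi_{\emptyset,\emptyset}:=\vol$. As $\F_p$ is injective, the $\Psi_{I,J}$ span the complex-valued invariant curvature measures of positive degree. Evaluating \eqref{star} at $e_1$, we obtain a formula which has the shape of Laplace's expansion of a determinant.

\begin{Corollary}
In every isotropic space,
\[
\Kin(\Psi_{I,J})=\sum\varepsilon(I',I'')\,\varepsilon(J',J'')\,\Psi_{I',J'}\otimes\Psi_{I'',J''}.
\]
The sum extends over all decompositions $I=I'\sqcup I''$, $J=J'\sqcup J''$ with $|I'|=|J'|$, and $\varepsilon$ is the sign of the shuffle.
\end{Corollary}

We turn to the quaternionic groups, where $n=4d$. Let $\alpha,\gamma$ run through the four pairs $Ac$ with $A,c\in\{1,2\}$. Let $\cS$ be the complex algebra which is freely generated by ten central elements $X_{\alpha,\gamma}=X_{\gamma,\alpha}$ of degree $2$ and eight anticommuting elements $Y_\alpha,Z_\alpha$ of degree $1$. The group $\SL(2)$ acts on the index $c$. The group $\SU(2)$ acts simultaneously on the index $A$ and on the pair $(Y,Z)$. In each case the action is the standard representation. In $\cS$ we put
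\begin{gather*}
\theta_c:=\tfrac12(Y_{2c}-Z_{1c}),\qquad q:=\theta_1\theta_2,\qquad Q:=\tfrac12(X_{11,22}-X_{21,12}),\\
X'_{\alpha,\gamma}:=X_{\alpha,\gamma}-Y_\alpha Z_\gamma-Y_\gamma Z_\alpha,\qquad D:=\sum_{\alpha,\gamma}X_{\alpha,\gamma}\,\frac\partial{\partial Z_\gamma}\frac\partial{\partial Y_\alpha},
\end{gather*}
with derivatives acting from the left. Let $\delta$ be the odd derivation with $\delta X_{\alpha,\gamma}=0$, $\delta Y_\alpha=X_{11,\alpha}$ and $\delta Z_\alpha=X_{21,\alpha}$. Let $N$ be the operator which multiplies a monomial in $X,Y,Z$ by its degree in $Y,Z$.

For a symmetric $4\times4$ matrix $W$ of variables, let $\partial_{\alpha,\gamma}$ be $\partial/\partial W_{\alpha,\gamma}$ if $\alpha=\gamma$, and half of it otherwise. We define $\cI_d\subset\cS$ as the ideal generated by all $f(X')$, where $f$ is a polynomial with
\[
f(\partial)\det(W)^{d-1}=0.
\]

\begin{Theorem}\label{ThmQuat}
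Let $G$ be $\Sp(d)$, $\Sp(d)\U(1)$ or $\Sp(d)\Sp(1)$, and let $H\subset\SU(2)$ be the trivial group, the diagonal torus or $\SU(2)$, respectively. There is an isomorphism of algebras
\[
(\cS/\cI_d)^{\SL(2)\times H}\cong\textstyle\bigoplus_p\cE^p_\C,
\]
which maps degree $2p$ to $\cE_\C^p$, preserves $q$ and $Q$, and has the following properties.
\begin{enumerate}
\item[(a)] If $f\in\cS$ has degree $2l$ in $Y,Z$, so that $l\le4$, then
\[
\F_sf=\frac{\Gamma(2d)}{2\,\Gamma(2d-\frac s2+l)}\sum_{j=0}^l\frac{(-1)^{l-j}}{j!}\,\Gamma\big(\tfrac s2+l-j\big)\,D^jf.
\]
\item[(b)] The local kinematic formulae are given by \eqref{main}, where $\cA^p=q\,\cE^{p-1}$ and, for $p,r\ge1$ and $k=p+r$,
\[
a\star b=\frac4{\Gamma(2d)^2}\begin{cases}\F_{4d-k}(\F_pa\cdot\F_rb),&k<4d,\\[.5ex]-\F_pa\cdot\frac\partial{\partial s}\F_sb\,\big|_{s=r},&k=4d.\end{cases}
\]
\item[(c)] $\cZ^p$ consists of the invariant classes of degree $2p$ whose representatives $f$ satisfy $\delta f-\theta_1(p+N)f\in\cI_d$.
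\end{enumerate}
\end{Theorem}

\begin{proof}
The isomorphism is obtained from Lemma~\ref{LemSp} by passing to invariants. An element of degree $m$ in $Y,Z$ corresponds to a homogeneous polynomial of degree $m$, and the Laplacian corresponds to $4D$. Thus (a) is a special case of Lemma~\ref{LemFourier}. By \eqref{Fs}, we have $\F_k^{-1}=4\Gamma(\frac n2)^{-2}\F_{n-k}$ on even functions, so (b) follows from \eqref{star}. Finally, $\delta(|x|^{-p-m}f)=\delta f-(p+m)\theta_1f$ on $\Sn$ if $f$ is homogeneous of degree $m$. This gives (c).
\end{proof}

By (c) and Theorem~\ref{ThmAlg}, the dimension $d$ enters the description of the algebra below degree $4d$ only through the ideal $\cI_d$.

For the octonionic planes, let $E_1,\dots,E_9$ be anticommuting symmetric involutions of $\R^{16}$ with $E_9e_1=e_1$. The products $E_iE_j$ with $i<j$ span the Lie algebra of $\Spin(9)$, and the stabilizer of $e_1$ is $\Spin(7)$. For a matrix $X$, let $\rho(X)$ be the derivation of $\Lambda$ which maps $\theta_c(x)$ to $\theta_c(Xx)$.

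\begin{Theorem}\label{ThmOct}
Let $G=\Spin(9)$, and identify $\cE^p$ with $(\D^p)^{\Spin(7)}$ by evaluation at $e_1$. Then the local kinematic formulae are given by \eqref{main} with $n=16$, where $a_m$ is the component of $a$ in the eigenspace of
\[
\sum_{i=1}^8\rho(E_iE_9)^2+\sum_{i=1}^7\rho(E_iE_8)^2
\]
for the eigenvalue $-m(m+14)$.
\end{Theorem}

\begin{proof}
The vectors $E_iE_9e_1$, $i\le8$, are orthonormal and lie in the $(-1)$-eigenspace of $E_9$. The vectors $E_iE_8e_1$, $i\le7$, are orthonormal, lie in the $(+1)$-eigenspace and are orthogonal to $e_1$. Each of these fifteen matrices $X$ satisfies $X^2=-\mathrm{id}$. Hence the curves $\ee^{tX}e_1$ are unit speed geodesics whose directions form an orthonormal basis of $e_1^\perp$. Since $a(\ee^{tX}e_1)=\ee^{t\rho(X)}a(e_1)$, the displayed operator is the spherical Laplacian on $\cE^p$.
\end{proof}

Generators of the required $\Spin(7)$-invariants are listed in \cite{KW}. Writing out Theorem~\ref{ThmQuat} or Theorem~\ref{ThmOct} in a prescribed basis is a finite task of linear algebra. We do not tabulate the results, nor do we determine minimal presentations of the algebras, but we give one example.

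In a quaternionic space form, let $I_1,I_2,I_3$ be a local quaternionic structure. Let $\II_V$ be the restriction of the second fundamental form of $\partial K$ to $\lin\{I_1u,I_2u,I_3u\}$. We denote by $C_0,C_1,B_1,B_2$ the curvature measures which integrate over $\partial K$, respectively, the constant $1$, the trace of $\II$, and the first and second elementary symmetric functions of $\II_V$.

\begin{Corollary}\label{CorEx}
In a quaternionic space form of real dimension $n\ge8$,
\[
\Kin(B_2)=B_2\otimes\vol+\vol\otimes B_2+C_0\otimes U+U\otimes C_0,\qquad U:=\frac{(4n+2)B_1+6C_1}{3n(n-1)}.
\]
\end{Corollary}

The calculation is carried out in Appendix~\ref{secApp}.

\section{Some auxiliary results}\label{secAux}

None of the results in this section depends on Theorem~\ref{ThmMain}. The first lemma takes the place of the integration over Grassmannians in \cite{HW}. It will be applied in Section~\ref{sub3}.

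\begin{Lemma}\label{LemAv}
Let $P$ be a polytope, $\beta$ a Borel set and $1\le p\le n$. For each $F\in\cF_{n-p}(P)$, the mean of the measures $\cH^p(\,\cdot\cap\vartheta N(P,F))$ over $\vartheta\in G$ is a finite multiple of $|x|^{p-n}\dd x$. If $f:\R^n\to\D^p$ is integrable with respect to this measure, then
\begin{multline*}
\int_G\sum_{F\in\cF_{n-p}(P)}\cH^{n-p}(F\cap\beta)\int_{\vartheta N(P,F)}\langle f(x),\Pi(\vartheta F^\perp)\rangle\,\cH^p(\dd x)\,\nu(\dd\vartheta)\\
=\frac1{\omega_n}\int_{\R^n}\big\langle f(x),\bPhi^p(P,\beta)(x/|x|)\big\rangle\,|x|^{p-n}\,\dd x.
\end{multline*}
\end{Lemma}

\begin{proof}
For fixed $u\in\Sn$, the vector $\vartheta u$ has distribution $\sigma$. Polar coordinates now give the first assertion. For the second, put
\[
f_0(u):=\int_0^\infty f(tu)\,t^{p-1}\,\dd t,\qquad w(u):=\int_G\vartheta^{-1}f_0(\vartheta u)\,\nu(\dd\vartheta).
\]
Then $w\in\cE^p$, and the left side equals $\Phi_w(P,\beta)=(w,\bPhi^p(P,\beta))$ by \eqref{coord}. As $\bPhi^p(P,\beta)$ is equivariant, this is equal to $\int\langle f_0,\bPhi^p(P,\beta)\rangle\,\dd\sigma$, which is the right side.
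\end{proof}

The next lemma is classical for harmonic polynomials (see \cite[Chap.~III, \S3]{Stein}). We include the proof, since we also need the estimates. Our convention is $\widehat f(\xi)=\int f(x)\ee^{-\ii\langle x,\xi\rangle}\dd x$, and $\Delta$ is the Laplacian of $\R^n$.

\begin{Lemma}\label{LemFourier}
Let $0<s<n$, let $h$ be a vector-valued homogeneous polynomial of degree $m$, and put $T(x):=\omega_n^{-1}|x|^{s-n}h(x/|x|)$. There are Schwartz functions $T_t$, $t>0$, with
\[
T=\int_0^\infty T_t\,\dd t,\qquad\int_0^\infty|T_t(x)|\,\dd t\le C|x|^{s-n},\qquad\int_0^\infty|\widehat{T_t}(\xi)|\,\dd t\le C|\xi|^{-s},
\]
and $\widehat T(\xi)=\int_0^\infty\widehat{T_t}(\xi)\,\dd t=2^s|\xi|^{-s}(\F_sh)(\xi/|\xi|)$. Moreover, on $\Sn$,
\begin{equation}\label{Fpoly}
\F_sh=\frac{\ii^{-m}\,\Gamma(\frac n2)}{2\,\Gamma(\frac{n-s+m}2)}\sum_{j\le m/2}\frac{(-1)^j}{4^jj!}\,\Gamma\big(\tfrac{s+m}2-j\big)\,\Delta^jh.
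\end{equation}
\end{Lemma}

\begin{proof}
Let $\lambda:=\frac{n-s+m}2$ and $T_t(x):=\omega_n^{-1}\Gamma(\lambda)^{-1}t^{\lambda-1}\ee^{-t|x|^2}h(x)$. The first two relations are then clear. Completing the square, we obtain
\begin{equation}\label{Gauss}
\int\ee^{-t|x|^2-\ii\langle x,\xi\rangle}h(x)\,\dd x=\Big(\frac\pi t\Big)^{n/2}(2\ii t)^{-m}\,\ee^{-|\xi|^2/(4t)}\sum_{j\le m/2}\frac{(-t)^j}{j!}\,\Delta^jh(\xi).
\end{equation}
Since $\frac{s+m}2-j>0$, we have
\[
\int_0^\infty t^{\lambda-1-\frac n2-m+j}\,\ee^{-|\xi|^2/(4t)}\,\dd t=\Gamma\big(\tfrac{s+m}2-j\big)\Big(\frac2{|\xi|}\Big)^{s+m-2j}.
\]
This proves the third relation. Both majorants are locally integrable and tempered, so $\widehat T=\int\widehat{T_t}\,\dd t$ as distributions. Hence $\widehat T(\xi)$ is $2^s|\xi|^{-s}$ times the right side of \eqref{Fpoly} at $\xi/|\xi|$. For harmonic $h$, this right side is $\F_sh$ by \eqref{Fs}. The general case follows, because $T$ depends only on the restriction of $h$ to $\Sn$, and does so linearly.
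\end{proof}

The following proposition evaluates the Gaussian integral to which Section~\ref{sub3} will lead.

\begin{Proposition}\label{PropMain}
Let $s,s'>0$ with $s+s'<n$, and let $a\in\cE^p$, $b\in\cE^r$. Let $w$ be a $\D^{p+r}$-valued homogeneous harmonic polynomial of degree $m$. Then
\begin{multline*}
\frac1{\omega_n^2}\iint\ee^{-|y+z|^2}\big\langle w(y+z),a(y/|y|)\,b(z/|z|)\big\rangle\,|y|^{s-n}|z|^{s'-n}\,\dd y\,\dd z\\
=\ii^m\,\frac{\Gamma(\frac{n-s-s'+m}2)}{\Gamma(\frac n2)}\int_{\Sn}\langle w,\F_sa\cdot\F_{s'}b\rangle\,\dd\sigma.
\end{multline*}
Moreover, $\ee^{-|y+z|^2}|w(y+z)|\,|y|^{s-n}|z|^{s'-n}$ is integrable over $\R^n\times\R^n$.
\end{Proposition}

\begin{proof}
The convolution of $|x|^{s-n}$ and $|x|^{s'-n}$ is a finite multiple of $|x|^{s+s'-n}$, which yields the last assertion. Put $\varphi(x):=\ee^{-|x|^2}w(x)$. By \eqref{Gauss},
\[
\widehat\varphi(-\xi)=\pi^{n/2}(\ii/2)^m\,\ee^{-|\xi|^2/4}\,w(\xi).
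\]
We may assume that $a$ and $b$ are spherical harmonics. Let $T_t$ and $T'_{t'}$ be the functions which Lemma~\ref{LemFourier} associates with $(a,s)$ and $(b,s')$. Parseval's formula gives
\[
\iint\langle\varphi(y+z),T_t(y)T'_{t'}(z)\rangle\,\dd y\,\dd z=(2\pi)^{-n}\int\langle\widehat\varphi(-\xi),\widehat{T_t}(\xi)\widehat{T'_{t'}}(\xi)\rangle\,\dd\xi.
\]
We integrate over $t$ and $t'$. The estimates of Lemma~\ref{LemFourier} and $s+s'<n$ justify the use of Fubini's theorem on both sides. In polar coordinates, the right side becomes the spherical integral in the assertion, multiplied by
\[
(2\pi)^{-n}\pi^{n/2}(\ii/2)^m\,2^{s+s'}\omega_n\int_0^\infty t^{n+m-s-s'-1}\ee^{-t^2/4}\,\dd t=\ii^m\,\frac{\Gamma(\frac{n-s-s'+m}2)}{\Gamma(\frac n2)}.\qedhere
\]
\end{proof}

The last lemma was used for Theorem~\ref{ThmQuat}. We identify $\R^{4d}$ with $\C^{2d}$ so that $e_1=(1,0,\dots,0)$, and so that $\Sp(d)$ is the group of unitary maps preserving
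\[
\Omega(v,v'):=\sum_{j=1}^d(v_{2j-1}v'_{2j}-v_{2j}v'_{2j-1}).
\]
For $x=(v_1,\dots,v_{2d})$, put $\zeta^1x:=(v_1,\dots,v_{2d})$ and $\zeta^2x:=(-\bar v_2,\bar v_1,\dots,-\bar v_{2d},\bar v_{2d-1})$. These are real linear, $\Sp(d)$-equivariant maps to $\C^{2d}$, and $\Omega(\zeta^1x,\zeta^2x)=|x|^2$. The commuting group $\Sp(1)$ acts on the pair $(\zeta^1,\zeta^2)$ by the standard representation of $\SU(2)$. Let
\[
\eta_{Ac}:=\sum_{i=1}^{4d}(\zeta^Ae_i)\,\theta_c(e_i)\in\C^{2d}\otimes\Lambda^1.
\]
The $8d$ components of these four vectors form a basis of $\Lambda^1_\C$.

\begin{Lemma}\label{LemSp}
The assignments
\[
X_{\alpha,\gamma}\mapsto\Omega(\eta_\alpha,\eta_\gamma),\qquad Y_\alpha\mapsto\Omega(\zeta^1x,\eta_\alpha),\qquad Z_\alpha\mapsto\Omega(\zeta^2x,\eta_\alpha)
\]
define an $\SL(2)\times\SU(2)$-equivariant homomorphism from $\cS$ to the $\Sp(d)$-equivariant polynomial maps $\R^{4d}\to\Lambda_\C$. It preserves $\theta_c$, $Q$ and $\delta$, and it transforms $4D$ into $\Delta$. Restriction to the unit sphere induces an isomorphism of $\cS/\cI_d$ onto the algebra of all $\Sp(d)$-equivariant maps $\Sn\to\Lambda_\C$.
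\end{Lemma}

\begin{proof}
The equivariance properties and the assertion on $\delta$ follow from the definitions. The assertions on $\theta_c$ and $Q$ follow from
\[
2\langle x,x'\rangle=\Omega(\zeta^1x,\zeta^2x')-\Omega(\zeta^2x,\zeta^1x').
\]
The $Y_\alpha$ are holomorphic and the $Z_\gamma$ are antiholomorphic linear functions of $v$. Hence $\Delta=4\sum_i\partial_{v_i}\partial_{\bar v_i}$ annihilates $Y_\alpha Y_\gamma$ and $Z_\alpha Z_\gamma$, and it maps $Y_\alpha Z_\gamma$ to $4X_{\alpha,\gamma}$. The chain rule gives $\Delta=4D$.

Evaluation at $e_1$ identifies the equivariant maps on $\Sn$ with the $\Sp(d-1)$-invariants in $\Lambda_\C$. At $e_1$ we have $Y_\alpha=\eta_{\alpha,2}$, $Z_\alpha=-\eta_{\alpha,1}$ and
\[
X'_{\alpha,\gamma}=\sum_{j=2}^d(\eta_{\alpha,2j-1}\eta_{\gamma,2j}-\eta_{\alpha,2j}\eta_{\gamma,2j-1}).
\]
Thus $\Lambda_\C$ is the graded tensor product of the exterior algebra on $Y,Z$, on which $\Sp(d-1)$ acts trivially, and the exterior algebra $\Lambda'$ on the $\eta_{\alpha,i}$ with $i\ge3$. The tensor invariants of the symplectic group are spanned by complete contractions with $\Omega$ (see \cite[Chap.~5.3]{GW}). So the invariants of $\Lambda'$ are generated by the $X'_{\alpha,\gamma}$, which proves surjectivity.

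The elements $X',Y,Z$ also generate $\cS$ freely. It therefore remains to find the polynomials $f$ with $f(X')=0$ in $\Lambda'$. Let $\operatorname{top}$ denote the coefficient of highest degree in $\Lambda'$. The pairing $\operatorname{top}(ff')$ is nondegenerate and invariant, and by averaging it is nondegenerate on the invariants. Hence $f(X')=0$ if and only if
\[
\operatorname{top}\big(f(X')\,\ee^{\operatorname{tr}WX'}\big)=f(\partial)\operatorname{top}\big(\ee^{\operatorname{tr}WX'}\big)
\]
vanishes for all symmetric $W$. Since $\operatorname{tr}WX'=2\sum_{j\ge2}\sum_{\alpha,\gamma}W_{\alpha,\gamma}\,\eta_{\alpha,2j-1}\eta_{\gamma,2j}$, the function $\operatorname{top}(\ee^{\operatorname{tr}WX'})$ is a nonzero multiple of $\det(W)^{d-1}$. The kernel is thus $\cI_d$.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}\label{secProof}

By (F1) and (F2), it is enough to identify the operator $\Kin$ of the flat model. Invariant curvature measures are determined by their values on simplices, so it suffices to prove \eqref{main} for polytopes $P,P'\subset\R^n$. The case $k=0$ is Fubini's theorem. Let $k\ge1$. In view of \eqref{coord}, we have to compute
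\[
J:=\int_G\int_{\R^n}\Phi_w\big(P\cap(\vartheta P'+t),\beta\cap(\vartheta\beta'+t)\big)\,\dd t\,\nu(\dd\vartheta)
\]
for $w\in\cE^k$. We may assume that $w$ is a spherical harmonic of some degree $m$, and we extend it to a homogeneous harmonic polynomial.

There are four steps. We first integrate over the translations, as in \cite[Chap.~4.4]{Schn} and \cite[Sect.~5.1]{HW}, and then dispose of the terms which involve a volume. The main step is the integration over $G$. In the last step we read off the coefficients, which for $k=n$ requires a passage to the limit.

\subsection{The translative part}\label{sub1}

Fix $\vartheta\in G$. For each pair of faces $F$ of $P$ and $F'$ of $P'$, we discard the translations $t$ in the boundary of $F-\vartheta F'$. They form a null set, which contains all of $F-\vartheta F'$ if $[F^\perp,\vartheta F'^\perp]=0$.

For the remaining $t$, the faces $F$ and $\vartheta F'+t$ meet only if $[F^\perp,\vartheta F'^\perp]>0$ and their relative interiors meet. Their intersection is then a face of $P\cap(\vartheta P'+t)$ with normal cone $N(P,F)+\vartheta N(P',F')$. Its codimension is the sum of the two codimensions, and every face arises from exactly one such pair.

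For $F\in\cF_{n-p}(P)$ and $F'\in\cF_{n-r}(P')$ with $p+r=k$, we put
\[
\lambda_{F,F'}:=\cH^{n-p}(F\cap\beta)\,\cH^{n-r}(F'\cap\beta').
\]
If $[F^\perp,\vartheta F'^\perp]>0$, then the coarea formula gives
\[
\int_{\R^n}\cH^{n-k}\big(F\cap\beta\cap(\vartheta(F'\cap\beta')+t)\big)\,\dd t=[F^\perp,\vartheta F'^\perp]\,\lambda_{F,F'}.
\]
Hence $J=\sum_{p+r=k}J^{p,r}$, where
\begin{multline}\label{Jpr}
J^{p,r}:=\int_G\sum_{F,F'}\lambda_{F,F'}\,[F^\perp,\vartheta F'^\perp]\\
\times\int_{(N(P,F)+\vartheta N(P',F'))\cap\Sn}\langle w(u),\Pi(F^\perp+\vartheta F'^\perp)\rangle\,\cH^{k-1}(\dd u)\,\nu(\dd\vartheta).
\end{multline}
Pairs with vanishing determinant are omitted here. The integrand is bounded in $\vartheta$, so no assumption of general position is needed.

\subsection{The cases $p\in\{0,k\}$}\label{sub2}

If $r=0$, then $F'=P'$ and $N(P',F')=\{0\}$, provided that $P'$ has interior points. Otherwise the sum is empty. In both cases,
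\[
J^{k,0}=\Phi_w(P,\beta)\vol(P'\cap\beta').
\]
Since $\Phi_w$ is $G$-invariant, we get $J^{0,k}=\vol(P\cap\beta)\,\Phi_w(P',\beta')$ in the same way. These are the required terms of \eqref{main}. From now on, let $p,r\ge1$, and put
\[
a:=\bPhi^p(P,\beta),\qquad b:=\bPhi^r(P',\beta').
\]
We have to show that $J^{p,r}=(w,a\star b)$.

\subsection{The rotational part}\label{sub3}

For a convex cone $C$ of dimension $k$, polar coordinates give
\[
\tfrac12\Gamma\big(\tfrac{k+m}2\big)\int_{C\cap\Sn}w\,\dd\cH^{k-1}=\int_C\ee^{-|x|^2}w(x)\,\cH^k(\dd x).
\]
Following \cite{HW}, we apply this to the cone in \eqref{Jpr} and substitute $x=y+z$ with $y\in N(P,F)$ and $z\in\vartheta N(P',F')$. The Jacobian is a second factor $[F^\perp,\vartheta F'^\perp]$. By \eqref{key}, the two factors combine with $\Pi(F^\perp+\vartheta F'^\perp)$ to the product $\Pi(F^\perp)\Pi(\vartheta F'^\perp)$. Therefore
\begin{equation}\label{J0}
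\tfrac12\Gamma\big(\tfrac{k+m}2\big)\,J^{p,r}=R(0),
\end{equation}
where, for $0\le\epsilon\le\frac12$,
\begin{multline*}
R(\epsilon):=\int_G\sum_{F,F'}\lambda_{F,F'}\int_{N(P,F)}\int_{\vartheta N(P',F')}\ee^{-|y+z|^2}|z|^{-\epsilon}\\
\times\big\langle w(y+z),\Pi(F^\perp)\,\Pi(\vartheta F'^\perp)\big\rangle\,\cH^r(\dd z)\,\cH^p(\dd y)\,\nu(\dd\vartheta).
\end{multline*}
The sum may now be taken over all pairs, since the integrand vanishes for those omitted before.

As $w$ is equivariant, the inner integrals do not change if one element of $G$ is applied to both polytopes. We average over this element and use the invariance of $\nu$. Then $P$ and $P'$ are moved by two independent elements of $G$.

Assume that $k-\epsilon<n$. By the first part of Lemma~\ref{LemAv} and the last part of Proposition~\ref{PropMain}, the resulting multiple integral converges absolutely. Its integrand is linear in each of the two double forms. We can thus apply Lemma~\ref{LemAv} first to $P$ and then to $P'$, and obtain
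\[
R(\epsilon)=\frac1{\omega_n^2}\iint\ee^{-|y+z|^2}\big\langle w(y+z),a(y/|y|)\,b(z/|z|)\big\rangle\,|y|^{p-n}|z|^{r-\epsilon-n}\,\dd y\,\dd z.
\]
Now Proposition~\ref{PropMain} yields
\begin{equation}\label{Reps}
R(\epsilon)=\ii^m\,\frac{\Gamma(\frac{n-k+\epsilon+m}2)}{\Gamma(\frac n2)}\,(w,\F_pa\cdot\F_{r-\epsilon}b)\qquad\text{if }k-\epsilon<n.
\end{equation}

\subsection{Simplifying the coefficients}\label{sub4}

First, let $k<n$. We take $\epsilon=0$ in \eqref{Reps} and compare with \eqref{J0} and \eqref{Fs}. This gives
\[
J^{p,r}=\ii^m\,\frac{2\,\Gamma(\frac{n-k+m}2)}{\Gamma(\frac n2)\,\Gamma(\frac{k+m}2)}\,(w,\F_pa\cdot\F_rb)=\big(w,\F_k^{-1}(\F_pa\cdot\F_rb)\big).
\]
By parity, $(a_lb_{l'})_m=0$ unless $l+l'-m$ is even. Inserting \eqref{Fs}, we arrive at the coefficients $c^{l,l',m}_{n,p,r}$ and at the first line of \eqref{star}.

Now let $k=n$. Then $w$ is constant and $m=0$. We claim that $R(\epsilon)\to R(0)$ as $\epsilon\downarrow0$. For this, we use
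\[
|z|^{-\epsilon}\le1+|z|^{-1/2}\,\mathbf 1\{|z|\le1\}.
\]
With the first summand in place of $|z|^{-\epsilon}$, the inner double integral of the absolute value is at most $|w|\,[F^\perp,\vartheta F'^\perp]\,\pi^{n/2}$, by \eqref{key} and the substitution made above. With the second summand, it is at most $|w|\,\pi^{p/2}$ times the integral of $|z|^{-1/2}$ over the unit ball of $\R^r$. Both bounds are finite and uniform in $\vartheta$, so the claim follows by dominated convergence.

Each product $a_lb_{l'}$ belongs to $\cE^n$ and hence is constant. If $l\ne l'$, its mean value is zero, so it vanishes. Since $n-p=r$, we get
\begin{equation}\label{top}
\F_pa\cdot\F_sb=\frac{\Gamma(\frac n2)^2}4\sum_l(-1)^l\,\frac{\Gamma(\frac{p+l}2)\,\Gamma(\frac{s+l}2)}{\Gamma(\frac{r+l}2)\,\Gamma(\frac{n-s+l}2)}\,a_lb_l.
\end{equation}
At $s=r$, all quotients are equal to $1$. Moreover,
\[
\sum_l(-1)^la_lb_l=a(u)\,b(-u)=0,
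\]
because both factors are divisible by $q(u)$. Thus \eqref{top} has a zero at $s=r$, which cancels the pole of $\Gamma(\frac\epsilon2)\sim2/\epsilon$ in \eqref{Reps}. Together with \eqref{J0}, this shows that
\[
J^{p,r}=\frac2{\Gamma(\frac n2)}\lim_{\epsilon\downarrow0}R(\epsilon)=-\frac4{\Gamma(\frac n2)^2}\,\frac\partial{\partial s}\,(w,\F_pa\cdot\F_sb)\Big|_{s=r}.
\]
The derivative of the quotient in \eqref{top} at $s=r$ is $\frac12\psi(\frac{r+l}2)+\frac12\psi(\frac{p+l}2)$. Hence we obtain the coefficients $c^l_{p,r}$ and the second line of \eqref{star}. Theorem~\ref{ThmMain} is proved.\qed

\appendix
\numberwithin{equation}{section}

\section{Explicit products in low degree}\label{secApp}

Here we prove Corollary~\ref{CorEx}. Put $q_i(x):=q(I_ix)$, $v:=q_1+q_2+q_3$ and $w:=q\,(q_1q_2+q_1q_3+q_2q_3)$. By \eqref{smooth}, we have $B_2=\Phi_w$, $B_1=\Phi_{qv}$, $C_1=\Phi_{qQ}$ and $C_0=\Phi_q$.

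Under the stabilizer of $e_1$ in $\Sp(d)\Sp(1)$, the space $e_1^\perp$ splits into two inequivalent irreducible parts of dimensions $3$ and $n-4$. Hence $q$ spans $\cA^1$, and $qv$, $q(Q-v)$ is an orthogonal basis of $\cA^2$. It follows that
\begin{equation}\label{low}
\bPhi^1=C_0\,q,\qquad\bPhi^2=\frac{B_1}3\,qv+\frac{C_1-B_1}{n-4}\,q(Q-v).
\end{equation}

Let $h:=qq_i$, which is $\Sp(d)$-equivariant, and $c:=\sqrt\pi\,\Gamma(\frac n2)/(4\Gamma(\frac{n+1}2))$. From \eqref{Fpoly} and $\Delta q=2Q$ we obtain
\begin{gather*}
\F_1q=c\,(Q-q),\qquad\F_2q=\tfrac14(Q-2q),\qquad\F_3q=c\,\tfrac{n-1}4\,(Q-3q),\\
\F_2h=\tfrac1n\big(2h-\tfrac14\Delta h+\tfrac1{32}\Delta^2h\big),\qquad\F_3h=c\,\big(\tfrac{15}4h-\tfrac38\Delta h+\tfrac1{32}\Delta^2h\big).
\end{gather*}
Since $q^2=0$, we have $q\,\partial q/\partial x_j=0$, and thus $q\Delta h=2Qh$. The operators $\F_s$ commute with multiplication by the constants $Q$ and $\Delta^2h$. Hence \eqref{star} gives
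\begin{equation}\label{prod}
q\star qQ=\frac{qQ^2}{n-1},\qquad q\star h=\frac{2\,Qh}{3n}+\frac{q\,\Delta^2h}{24\,n(n-1)}.
\end{equation}
In fact, $\F_3$ maps the right side of the second equation to
\[
\tfrac cn\big(\tfrac52Qh-\tfrac14Q\Delta h+\tfrac1{32}(Q-q)\Delta^2h\big)=\F_1q\cdot\F_2h,
\]
and it maps the right side of the first to $\frac c4(Q-3q)Q^2=\F_1q\cdot\F_2(qQ)$.

The value $w(u)$ is the sum of the three forms $q(u)\Pi(L)$ with $L=\lin\{I_ju,I_{j'}u\}$, $j<j'$. This shows that $(w,qQ^2)=6$ and $(w,Qh)=2$. Further, $\frac18\Delta^2h$ is the mean of $h(x)$ for a standard Gaussian vector $x$. If $b,b'$ is an orthonormal basis of $L$, then
\[
\langle h(x),\Pi(L)\rangle=\big(\langle x,b\rangle\langle I_ix,b'\rangle-\langle x,b'\rangle\langle I_ix,b\rangle\big)^2.
\]
The mean of this expression is $8$ if $I_iL=L$, and it is $2$ if $I_iL\perp L$. The first case occurs once and the second twice, so $(w,q\Delta^2h)=96$. From \eqref{prod} we conclude that
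\[
(w,q\star qv)=\frac{4(n+2)}{n(n-1)},\qquad\big(w,q\star q(Q-v)\big)=\frac{2(n-4)}{n(n-1)}.
\]
By \eqref{low}, this means that $(w,q\star\bPhi^2)=U$. The corollary is now the case $k=3$ of Theorem~\ref{ThmMain}.

\end{document}
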